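\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{convention}[theorem]{Convention}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\fix}{fix}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\mB}{\mathcal B}
\newcommand{\mG}{\mathcal G}
\newcommand{\mH}{\mathcal H}
\newcommand{\mP}{\mathcal P}
\newcommand{\sm}{\setminus}
\newcommand{\step}[1]{\vskip 6pt\noindent\emph{#1}}

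\begin{document}

\title{The group of locally flat knotted 3-balls in $S^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Up to isotopy fixing the boundary, the locally flat $3$-balls spanning the unknot in $S^4$ form a group isomorphic to $\BZ^\infty\oplus(\BZ/2)^\infty\oplus(\BZ/4)^\infty$. This is the topological mapping class group of $S^1\times B^3$. The homotopically trivial mapping classes of $S^1\times S^3$ form a group $\BZ^\infty\oplus(\BZ/2)^\infty$, for which we give a basis. In the smooth category we find all relations, modulo $\Diff(B^4\fix\partial)$, among barbell diffeomorphisms whose cuffs form an unlink.
\end{abstract}

\maketitle

\section{Introduction}

This paper classifies knotted $3$-balls in the topological category. Let $U\subset S^4$ be a great $2$-sphere. Its exterior is $M=S^1\times B^3$. By the topological Sch\"onflies theorem and the Alexander trick, $f\mapsto f(\{1\}\times B^3)$ identifies the abelian group
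$$\mG=\pi_0\Homeo(S^1\times B^3\fix\partial)$$
with the set of locally flat $3$-balls bounded by $U$, up to isotopy fixing $U$. We write $\Homeo_0$ and $\Diff_0$ for the automorphisms homotopic to the identity.

The main theorem of Budney and Gabai \cite{BG} says that $\pi_0\Diff(S^1\times B^3\fix\partial)$ and $\pi_0\Diff_0(S^1\times S^3)$ contain infinitely many linearly independent elements, even modulo $\Diff(B^4\fix\partial)$. Their examples are barbell diffeomorphisms. Watanabe \cite{Wa} independently proved the first statement by surgery on theta graphs. Budney and Gabai \cite{BG2} later showed that their elements stay independent in $\mG$. Galvin and Nonino \cite{GN} realized the Hatcher--Wagoner obstructions by topological pseudo-isotopies of $4$-manifolds with good fundamental group. These results bound mapping class groups from below. Our main result computes both groups in the topological category.

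In \S\ref{barbell} we define barbell diffeomorphisms $\Theta_{m,n}$ of $M$ for $0\le m\le n$, $n\ge1$. Put $\alpha_{2j}=\Theta_{0,2j}+\Theta_{j,j}$.

\begin{theorem}\label{main}
There are homeomorphisms $h_1,h_2,\dots$ of $M$ and an integer $d\ge1$ such that
\begin{align*}
\mG&=\bigoplus_{0<m<n}\BZ\,\Theta_{m,n}\oplus\bigoplus_{k\ge1}\BZ/2\;\Theta_{0,k}\oplus\bigoplus_{k\ge1}\BZ/4\;h_k\oplus\bigoplus_{d\nmid j}\BZ/2\;\alpha_{2j},\\
\pi_0\Homeo_0(S^1\times S^3)&=\bigoplus_{0<m<n}\BZ\,\Theta_{m,n}\oplus\bigoplus_{j\ge1}\BZ/2\;\Theta_{0,2j}\oplus\bigoplus_{k\ge1}\BZ/2\;h_k .
\end{align*}
In particular $\mG\simeq\BZ^\infty\oplus(\BZ/2)^\infty\oplus(\BZ/4)^\infty$.
\end{theorem}

The $h_k$ are built from twisted Whitney discs, like the Hatcher--Wagoner diffeomorphisms of $S^1\times B^n$ \cite{HW}. In high dimensions those have order two. Here they have order four, and their squares are products of barbells that die in $S^1\times S^3$. We do not determine $d$, which has no effect on the isomorphism type. We expect that $d=1$, so that the last summand of $\mG$ is absent.

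The full smooth groups remain unknown, but we compute the subgroups in which the examples of \cite{BG} lie. Call a barbell \emph{unknotted} if its cuffs bound disjoint $3$-balls.

\begin{theorem}\label{smooth}
Modulo $\Diff(B^4\fix\partial)$, the unknotted barbells in $M$ generate the subgroup
$$\bigoplus_{0<m<n}\BZ\,\Theta_{m,n}\oplus\bigoplus_{k\ge1}\BZ/2\;\Theta_{0,k}\oplus\bigoplus_{k\ge1}\BZ/2\;\Theta_{k,k}$$
of $\pi_0\Diff(M\fix\partial)$. Its image for $\Diff_0(S^1\times S^3)$ is $\bigoplus\BZ\,\Theta_{m,n}\oplus\bigoplus\BZ/2\;\Theta_{0,2j}$. Both groups inject into the topological mapping class groups.
\end{theorem}

Here is the plan. In \S\ref{barbell} we derive the relations among barbells. In \S\ref{generators} we show that barbells and the $h_k$ generate $\mG$. In \S\ref{gauss} we define invariants from configurations of two points, and in \S\ref{values} we evaluate them on barbells. They detect everything except the $\alpha_{2j}$ and the $h_k$. In \S\ref{polygons} we use polygons to show that the $2h_k$ are independent. The theorems are deduced in \S\ref{proofs}, and \S\ref{questions} lists what is left open.

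\section{Relations Among Barbell Diffeomorphisms}\label{barbell}

\begin{convention}\label{conv}
Submanifolds are locally flat and homeomorphisms fix the boundary. We freely use transversality, the existence and uniqueness of normal bundles, and generic immersions and regular homotopies of surfaces \cite{FQ}, \cite{PRT}. A finite transverse collection of surfaces in a connected $4$-manifold is smooth in some smoothing of the complement of a point \cite[Ch.~8]{FQ}. We use this to import smooth arguments, as in \cite{CK}.

A homeomorphism supported in a ball is trivial in $\mG$. Hence so is one supported in a null homotopic $S^1\times B^3$.
\end{convention}

Identify the interior of $M$ with $\BR^4/t$, where $t(x)=x+e$ and $e=(1,0,0,0)$. Let $t_a$ be $t$ followed by rotation through $2\pi a$ in the last two coordinates. Rotating each slice $\{r\}\times\BR^3$ through $2\pi ar$ identifies $\BR^4/t$ with $\BR^4/t_a$. A tube parallel to $e$ and far from the axis of rotation projects to a copy of $M$ in $\BR^4/t_{1/j}$ that winds $j$ times. This embedding induces a homomorphism $V_j:\mG\to\mG$.

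A barbell consists of two spheres $P_1,P_2$, the \emph{cuffs}, and an arc from $P_1$ to $P_2$, the \emph{bar}. We need the following from \cite[\S5]{BG}. Surgery on $P_1$ produces a circle, and the barbell map is obtained by isotopy extension from spinning this circle along the bar and around $P_2$. Exchanging the cuffs, or reversing the orientation of one, inverts the map.

\begin{definition}
Let the cuffs bound disjoint balls $B_1,B_2$. Lift the bar to $\BR^4$, and let $\tilde B_1,\tilde B_2$ be the lifts at its ends. Record a crossing of $t^i\tilde B_1$ as $x_i^{\pm1}$ and a crossing of $t^j\tilde B_2$ as $y_j^{\pm1}$. The resulting word $w$ determines the barbell up to isotopy. Let $\beta(w)$ be its class and let $\mB\subset\mG$ be the subgroup generated by these classes. Put
$$\Theta(a,b,c)=\beta(y_{a-c}\,x_{b-a}),\qquad\Theta_{m,n}=\Theta(0,m,m+n).$$
\end{definition}

Note that $V_j\Theta_{m,n}=\Theta_{jm,jn}$, and that $\Theta_{0,0}$ is supported in a ball. The next lemma is a form of Kosanovi\'c's expansion of barbells into graspers \cite[\S7]{Ko}.

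\begin{lemma}\label{expand}
$\beta(w)$ is a sum over the pairs consisting of a letter $x_i^\epsilon$ and a letter $y_j^\delta$ of $w$. A pair contributes $\epsilon\delta\,\beta(x_iy_j)$ if the $x$ comes first, and $\epsilon\delta\,\beta(y_jx_i)$ otherwise.
\end{lemma}

\begin{proof}
In the complement of the bar, $P_2$ is homotopic to the sum of small spheres linking the bar where it crosses $B_2$. So the spinning splits into spinnings about these spheres \cite[\S4.1]{BG}. Each gives a barbell whose word is $w$ with all but one of the $y$'s erased. Exchange the cuffs and repeat. The exponents are removed by reversing orientations of cuffs.
\end{proof}

\begin{proposition}\label{relations}
$\Theta(a,b,c)$ is skew symmetric, and is unchanged when all three entries are translated or negated. Also $\beta([x_i,y_j])=\Theta(0,i,j)$. Thus $\mB$ is generated by the $\Theta_{m,n}$ with $0\le m\le n$, $n\ge1$, and
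$$\Theta_{n,m}=-\Theta_{m,n},\qquad2\Theta_{0,k}=0=2\Theta_{k,k}.$$
\end{proposition}

\begin{proof}
Put $T(p,q)=\beta(y_{-q}x_p)=\Theta(0,p,q)$ and $D(p,q)=\beta(x_py_{-q})$. Exchanging the cuffs gives $T(p,q)=-T(-q,-p)$, and the same for $D$.

Take the trivial barbell with word $y_j$. Tube $B_1$ to the boundary of a neighborhood of $B_2$, along an arc from $\tilde B_1$ to $t^l\tilde B_2$. With this new spanning ball the word is $x_{j-l}^{-1}y_jx_{j-l}x_{-l}^{-1}$. Lemma \ref{expand} gives the first equality below, and exchanging the cuffs gives the second:
\begin{equation}\label{ihx}
D(p,q)=T(p,q)-T(p+q,q)=T(p,q)-T(p,p+q).
\end{equation}
Hence $\Theta(a,b,c)=\Theta(-c,-a,-b)=-\Theta(-a,-c,-b)$, and the symmetries follow. Finally $\beta([x_i,y_j])=D(i,-j)-T(i,-j)=\Theta(0,i,j)$.
\end{proof}

These arguments are smooth, so the relations also hold smoothly modulo $\Diff(B^4\fix\partial)$.

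\begin{lemma}\label{loops}
Let $Y$ be a compact oriented $4$-manifold with $\pi_2Y=0$, and $c$ a circle whose class generates its own centralizer. Let $g$ be isotopic to $\id$ and equal to $\id$ on a neighborhood $N(c)$. On the exterior of $c$, $g$ is isotopic to a product of barbell maps whose cuffs are meridians of $c$, and twists along $\partial N(c)$ by loops in $SO(2)\times SO(3)$.
\end{lemma}

\begin{proof}
By \cite{EK}, $g$ is a product of homeomorphisms $u$ supported in small balls. Each ball misses a parallel copy $c'$ of $c$. Let $A$ be the annulus between $c$ and $c'$. Up to a homeomorphism supported in a ball, $u$ identifies the exteriors of $c$ and $u(c)$ in the same way as sliding along $A$ and back along $u(A)$. So we may assume that $g$ comes from a cycle of slides along annuli. Put these in general position and smooth them by Convention \ref{conv}.

We now have a smooth loop of framed circles. After composing with rotations of the circle and of its framing, it is null homotopic through framed immersions. A generic null homotopy has finitely many double points. Each contributes a spinning of the circle about itself, hence a barbell as described \cite[\S5]{BG}.
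\end{proof}

\begin{proposition}\label{kernel}
The map $\mG\to\pi_0\Homeo_0(S^1\times S^3)$ is onto. Its kernel is generated by the elements $\alpha_k$, $k\ge1$, where $\alpha_k=\Theta_{0,k}$ for odd $k$ and $\alpha_{2j}=\Theta_{0,2j}+\Theta_{j,j}$.
\end{proposition}

\begin{proof}
As in \cite[\S3]{BG}, an element of $\Homeo_0$ can be isotoped to fix a neighborhood of $c=S^1\times\{*\}$. Apply Lemma \ref{loops} to the kernel. The twists are trivial, since the rotations extend over $M$. The bar of a barbell on two meridians of $c$ can be taken to run monotonically along the core of $M$. Up to sign we obtain the barbells $\theta_k$ of \cite{BG}, with words $\prod_{l=1}^{k-1}y_{l-k}x_l$. By Lemma \ref{expand}, \eqref{ihx} and skew symmetry,
$$\theta_k=\sum_{0<p,q<k}T(p,q)-\sum_{\substack{p,q>0\\p+q<k}}\Theta_{p,q}=\sum_{0<p<k}\Theta_{0,p}+\sum_{0<2p<k}\Theta_{p,p}.$$
So $\theta_1=0$ and $\theta_{k+1}-\theta_k=\alpha_k$.
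\end{proof}

The idea of the next lemma is taken from \cite{KT}.

\begin{lemma}\label{push}
Let $D,D'$ be proper discs in a $4$-manifold $N$ that agree near the boundary and induce the same framing there. Let $S$ be a framed embedded sphere meeting each transversely in one point. Then there is a homeomorphism $H$ with $H(D')=D$ which is the identity near $S$, and which becomes isotopic to $\id$ after surgery on $S$. If $N\subset M$ and $S$ is unknotted in $M$, then $H\in\mB$.
\end{lemma}

Here we first isotope $D'$ near $S$ so that it agrees with $D$ there.

\begin{proof}
Surger $S$ to a circle $c$. The discs become annuli from $c$ to $\partial D$. Retract the annulus $D'$ into a collar of $\partial D$, carrying $c$ along, and then expand it along $D$. The framing hypothesis says that $N(c)$ returns to itself pointwise. Let $H$ be the end of an ambient extension. If $S$ is unknotted, surgery turns $M$ into $M\#(S^1\times S^3)$ and Lemma \ref{loops} applies. The meridians of $c$ are parallel copies of $S$, and $\partial N(S)$ lies in a ball.
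\end{proof}

\section{Whitney Discs and Generators}\label{generators}

In this section we describe an arbitrary element of $\mG$ by Whitney discs, and study how it depends on the discs. The setting is that of Quinn's isotopy theorem \cite{Q2}, \cite{GGHKP}.

\begin{definition}
Let $X=M\#g(S^2\times S^2)$ and let $G=\bigcup G_i$ be the spheres $\{*\}\times S^2$. A \emph{system} is a union $R=\bigcup R_i$ of $g$ disjoint framed spheres, and $X_R$ is the result of surgery on it. It is \emph{dual} to $G$ if $R_i\cap G_j$ consists of $\delta_{ij}$ transverse points. In that case $X_R$ and $X_G=M$ are both obtained by adding balls to the exterior of $R\cup G$, so they are canonically identified up to isotopy.

A \emph{marking} of $R$ is an isotopy class of homeomorphisms $M\to X_R$. Markings are carried along by isotopies of $R$. A marked system dual to $G$ has a \emph{value} $M\to X_R\to X_G$ in $\mG$.
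\end{definition}

Choices of tubular neighborhoods do not matter here. They change the value by homeomorphisms supported near the surgery circles, which are null homotopic.

\begin{definition}
Let $R$ be a marked system transverse to $G$. A \emph{tower} of height $n$ consists of collections $W^1,\dots,W^n$ of immersed framed Whitney discs with disjoint embedded boundaries, such that:

i) $W^1$ pairs the points of $R\cap G$, except for one point of each $R_i\cap G_i$;

ii) $W^{j+1}$ pairs all double points of $W^j$, and $W^n$ has no double points;

iii) the interior of each level misses $R$, $G$ and the lower levels.

\noindent Whitney moves, from the top down, make $R$ dual to $G$. The resulting value is the \emph{value} of the tower. A tower of height one is a \emph{Whitney system}. The \emph{germ} of a Whitney disc consists of its two boundary arcs and the normal directions in which it leaves them.
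\end{definition}

Read backwards, a tower arises from a dual pair by successive finger moves. At each stage the complement has fundamental group $\BZ$. So a finger arc is determined up to isotopy by the components that it joins and an integer \emph{label}.

A \emph{guard} of a tower is a parallel copy $G^*$ of $G$ that is dual to $R$ and misses the Whitney discs. By putting the finger arcs in standard position, level by level, we see that every tower has a guard. We can even arrange that the product regions between $G$ and $G^*$ miss the interiors of the Whitney discs.

\begin{lemma}\label{guard}
Two towers on $R$ with a common guard have the same value modulo $\mB$.
\end{lemma}

\begin{proof}
The towers move $R$ to systems $R',R''$, each dual to both $G$ and $G^*$. These isotopies preserve duality with $G^*$, so they give the same map $M\to X_{G^*}$. We must compare the identifications $X_{G^*}\to X_G$ made through $R'$ and through $R''$.

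In the exterior of $G$ the two systems are collections of discs with common duals $G^*$. Apply Lemma \ref{push} to one disc at a time, in the complement of the other duals and of the discs already matched. This carries $R'$ to $R''$ by a homeomorphism that is trivial on $X_{G^*}$. On $X_G$ it lies in $\mB$, because each $G_i^*$ is unknotted there.
\end{proof}

\begin{lemma}\label{clean}
Let $K$ be the union of $R$, $G$ and the first $n-1$ levels of a tower, and let $G^*$ be a guard of that tower. Consider germs of Whitney discs for an $n$-th level that bound framed immersed discs in $X\sm(G\cup G^*)$.

i) These germs bound disjoint embedded framed discs $C$ in $X\sm(K\cup G^*)$.

ii) If they also bound disjoint embedded framed discs $C'$ in $X\sm K$, then $C$ can be chosen homotopic to $C'$ in $X\sm K$.
\end{lemma}

\begin{proof}
i) Push every intersection of the immersed discs, with each other or with $K$, down to $R$. Then tube into parallel copies of $G^*$ along disjoint paths in $R$.

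ii) The same procedure has two further consequences. First, $\pi_1(X\sm(K\cup G^*))=\pi_1(X\sm(G\cup G^*))$, which is free. Second, the meridians of $R$ and of the $W^j$ bound disjoint framed embedded discs near $K\cup G^*$. Surgering Clifford tori along them gives disjoint framed embedded spheres $S_i$, dual to the given germs and missing $K\cup G^*$.

Closed surfaces in $X\sm K$ have zero equivariant intersection with $G^*$, since they miss $G$. Hence $H_2(X\sm(K\cup G^*);\BZ[t^{\pm1}])$ maps onto $\pi_2(X\sm K)$. Subgroups of free groups have $H_2=0$, so these classes are spherical in $X\sm(K\cup G^*)$. We can therefore choose framed immersed discs there that are homotopic to $C'$. Their double points cancel in pairs over $\BZ[t^{\pm1}]$. Remove them by tubing into copies of the $S_i$, treating the two points of each pair alike. The copies cancel in $\pi_2(X\sm K)$.
\end{proof}

The reason for using towers is that higher discs have better duals. A meridian of $W^j$ bounds a punctured Clifford torus, whose standard curves are meridians of $W^{j-1}$, or of $R$ and $G$ if $j=1$. Use parallel tori and disjoint paths in the sheets. Then any finite family of meridians of $W^j$ bounds disjoint framed embedded gropes of height $i\le j$, near the tower, whose tips are meridians of level $j-i$.

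We use two results about gropes. Solvable groups $\pi$ are \emph{good} \cite{FT}: given a homomorphism to $\pi$ from the fundamental group of a properly immersed disc-like capped grope of height two, the grope contains an immersed disc with the same framed boundary whose double point loops map to $1$. Next let $\Gamma^c\subset N$ be a properly immersed disc-like capped grope of height at least $1.5$, with body $\Gamma$ and thickening $\nu\Gamma^c$. If $\pi_1(\nu\Gamma^c\sm\Gamma)\to\pi_1(N\sm\Gamma)$ has good image, then the framed boundary of $\Gamma^c$ bounds an embedded disc in $N$ \cite[Theorem 3.4]{CP}.

\begin{lemma}\label{seven}
Two towers of height seven with the same first six levels and the same top germs have the same value modulo $\mB$.
\end{lemma}

\begin{proof}
We match the top discs one at a time. Let $N$ be the exterior of $R$, $G$, the first six levels and the discs already matched. Let $D,D'$ be the next pair, pushed apart near the boundary and made transverse. It suffices to find, after an isotopy of $D'$, a common framed dual $S\subset N$ that is unknotted in $X\sm(R\cup G)$. Indeed, Lemma \ref{push} then carries $D'$ to $D$ by a homeomorphism that lies in $\mB$ on both $X_R$ and $X_G$.

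\step{Step 1: A solvable fundamental group.} Both $N\sm D$ and $N\sm D'$ have fundamental group $\BZ$. So the kernel $I$ of $\pi_1(N\sm(D\cup D'))\to\BZ$ is normally generated by a meridian $\mu$ of $D$, and also by a meridian $\mu'$ of $D'$. A finger move of $D'$ through $D$ along $g$ is an isotopy of $D'$ that adds the relation $[\mu,g\mu'g^{-1}]=1$. All these relations together kill $[I,I]$.

Choose a finite graph that carries the fundamental group and touches each disc once. Do the countably many finger moves in disjoint shells converging to the graph. Let $N_\infty$ be the complement of the graph, $D$, and the modified $D'$. Then $\pi_1N_\infty$ is the direct limit, so it is metabelian. A compact subset of $N_\infty$ misses $D$ and an isotopic copy of $D'$.

\step{Step 2: A meridian of $W^6$ bounds a framed embedded disc in $N_\infty$.} Meridians of $W^1$ lie in $[I,I]$, so they are null homotopic in $N_\infty$. Hence meridians of $W^4$ bound capped gropes of height three with disjoint bodies. The caps can be framed by interior twists, since $X$ is spin. Contraction and push-off \cite[\S2.3]{FQ} gives disjoint capped gropes of height two. By goodness these contain disjoint immersed discs with null homotopic double point loops.

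Do all this outside a thin neighborhood of the first six levels. Inside that neighborhood, a meridian of $W^6$ bounds a grope $\Gamma$ of height two. Cap it with the discs just found. The group $\pi_1(\nu\Gamma^c\sm\Gamma)$ is generated by a meridian of the base surface and the double point loops. The latter die in $N_\infty\sm\Gamma$. So the image is cyclic, and \cite{CP} gives the embedded disc $E$.

\step{Step 3: The dual.} A Clifford torus at a double point of $W^6$ meets each of $D,D'$ once. Write it as $\partial E\times S^1$, and let $S$ be the result of surgery along $E\times\partial J$, where $J\subset S^1$ is a short arc. The factor $S^1$ bounds a small disc in a sheet of $W^6$. In $X\sm(R\cup G)$ we can push the annulus $\partial E\times(S^1\sm J)$ across parallel copies of that disc to $\partial E\times J$. This takes $S$ to $\partial(E\times J)$, which is unknotted.
\end{proof}

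\begin{proposition}\label{descent}
Let two towers of height $n\le7$ agree below the top level. If $n=1$, assume that they have the same germs. Then they have the same value modulo $\mB$.
\end{proposition}

\begin{proof}
Let $C,C'$ be the top levels and $K$ the rest. Choose a guard $G^*$ of the first tower whose product regions miss the interiors of the Whitney discs. The germs of $C'$ bound immersed discs in $X\sm(G\cup G^*)$. For $n=1$ we can take $C$. For $n\ge2$ the germs lie in the complement of the product regions, whose fundamental group is $\BZ$. As $X$ is spin, the discs can be framed by interior twists.

By Lemmas \ref{clean} and \ref{guard} we may now assume that $C$ has the same germs as $C'$ and is homotopic to it in $X\sm K$. For $n=7$ apply Lemma \ref{seven}. For $n<7$ take a regular homotopy from $C$ to $C'$ in which the finger moves precede the Whitney moves. Its middle stage has two collections of Whitney discs. They give two towers of height $n+1$ that agree below the top and have the given values. Use downward induction.
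\end{proof}

\begin{construction}\label{h}
Let $g=1$. Start with the standard marked system, of value $0$. Do one finger move with label $1$, and let $W$ be the Whitney disc that undoes it. Twist $W$ once about each boundary arc, so that the two changes of framing cancel. Remove the new intersections with $R\cup G$ by tubing into parallel copies of the two original spheres. A surgered Clifford torus is a framed embedded algebraic dual. So the disc embedding theorem \cite[5.1A]{FQ} gives an embedded Whitney disc with the twisted germ. Let $h\in\mG$ be its value.

Put $h_k=V_kh$, and let $\mH$ be the subgroup generated by $\mB$ and the $h_k$. This is the construction used to realize the framing obstruction to pseudo-isotopy in \cite{HW}, \cite{Si}, \cite{GN}.
\end{construction}

\begin{proposition}\label{germs}
Any two Whitney systems $W,W'$ on $R$ have the same value modulo $\mH$. If each $R_i\cap G_i$ is one point, they have the same value modulo $\mB$. Also $2h\in\mB$.
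\end{proposition}

\begin{proof}
By Proposition \ref{descent} it suffices to change $W$ until it has the germs of $W'$.

\step{Step 1: The pairing.} Two fingers with the same components and label can be isotoped into a ball, so that their four intersection points lie in a row. There we can replace the pairing $(12)(34)$ by the nested pairing $(23)(14)$. Likewise a finger from $R_i$ to $G_i$ with label $0$ can be moved next to the unpaired point, and $(12)$ replaced by $(23)$. These changes take place in a ball, so they preserve the value. They generate all changes of pairing.

\step{Step 2: The arcs.} Write a germ as $(a,u;b,v)$, where $a\subset R$ and $b\subset G$ are the arcs and $u,v$ the normal directions. Keep the arcs $a$, and replace the arcs $b$ by any disjoint arcs $b'$ with the same ends. For a suitable $v'$, equal to $v$ if $b'=b$, the new germ is null homotopic in the complement of $G$ and a guard. Take any $u'$ of the parity that makes the framing obstruction even. Lemmas \ref{clean} and \ref{guard} give a Whitney system with the new germs and the same value modulo $\mB$. The same holds with $R$ and $G$ exchanged.

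So we can reach the arcs of $W'$, and then change each $u$ and each $v$ by any even number of twists. Both systems are framed. Hence at each disc the remaining difference is either nothing or one twist of both $u$ and $v$.

\step{Step 3: The odd twist.} Consider a finger from $R_i$ to $G_j$ with label $k$. We may choose a twisted disc for it before making the other fingers, since their arcs miss that disc generically. So suppose that it is the only finger.

If $i=j$ and $k>0$, implant Construction \ref{h} by $V_k$. The value changes by $h_k$. If $i=j$ and $k<0$, exchange $R$ and $G$ to obtain $-h_{|k|}$. If $i=j$ and $k=0$, implant it in a ball, and the value is unchanged.

If $i\ne j$, choose a twisted disc as in Construction \ref{h}. During the finger move and the Whitney move only $R_i$ moves, and it stays dual to $G_i$. The identification $X_R\to X_G$ can be made by first replacing $R_i$ with $G_i$, and in this form it is defined throughout the isotopy. So the value is unchanged.

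Finally, twisting twice in Construction \ref{h} gives the value $2h$ and a germ that differs from that of $W$ by even twists. So $2h\in\mB$.
\end{proof}

\begin{proposition}\label{isotopy}
Isotopic marked systems dual to $G$ have the same value modulo $\mH$.
\end{proposition}

\begin{proof}
Any system in the isotopy class that is transverse to $G$ has a Whitney system after some finger moves \cite[\S7.1]{FQ}. Two sets of finger moves can be done simultaneously, missing given Whitney discs. So by Proposition \ref{germs} each such system has a well defined value in $\mG/\mH$, which is unchanged by finger and Whitney moves.

As in Lemma \ref{loops}, fragmentation replaces the isotopy by a sequence of slides across embedded copies of $R\times I$, with the same effect on the marking. Make these copies and their ends transverse to $G$. Each meets $G$ in a locally flat $1$-manifold. Isotope the product structure, rel ends, so that this $1$-manifold is smooth and the height function on it is Morse. The slide then consists of finger moves, Whitney moves, and isotopies through transverse systems.
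\end{proof}

\begin{theorem}\label{generate}
$\mG=\mH$.
\end{theorem}

\begin{proof}
Let $f\in\Homeo(M\fix\partial)$. It is homotopic to $\id$ rel boundary, and the topological structure set of $S^1\times B^4$ rel boundary is trivial \cite[Essay V]{KS}. So there is a pseudo-isotopy $F$ from $\id$ to $f$. With the control map $\mathrm{pr}_M\circ F$, the smooth manifold $M\times I$ is an arbitrarily well controlled $h$-cobordism.

Quinn's controlled $h$-cobordism theorem \cite[\S7.2]{FQ} provides an arbitrarily well controlled product structure. Its proof constructs this structure from a smooth handle decomposition with only $2$- and $3$-handles, by cancelling them along a topological Whitney system in the middle level $X$. Let $G$ be the belt spheres and $R$ the attaching spheres, marked by $X_R=M\times1$. The value of the Whitney system is a homeomorphism close to $f$. By local contractibility \cite{EK} it is isotopic to $f$.

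After summing $X$ with copies of $S^2\times S^2$ there is also a smooth Whitney system for $R$ and $G$ \cite{Q1}. Let $R',G'$ be the standard spheres of the new summands. Cancelling $R$ against $G$ smoothly gives a diffeomorphism $\phi$ of the stabilized $M$ that is smoothly pseudo-isotopic to $\id$. Gabai \cite[Theorem 2.5]{Ga2} proved that a diffeomorphism is stably isotopic to $\id$ if it has a pseudo-isotopy with vanishing $\mathrm{Wh}_2$ obstruction. Since $\mathrm{Wh}_2(\BZ)=0$, we may assume that $\phi$ is isotopic to $\id$.

Now do the smooth Whitney moves on $R$, and then return $\phi(R')$ to $R'$ by this isotopy. This takes $R\cup R'$ to a system dual to $G\cup G'$ with value $0$. The topological Whitney moves take it to one with value $f$. By Proposition \ref{isotopy}, $f\in\mH$.
\end{proof}

\section{Invariants from Gauss Maps}\label{gauss}

From now on elements of $\mG$ are represented by compactly supported homeomorphisms of $\BR^4/t$, and we use the same letters for their lifts to $\BR^4$.

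\begin{definition}
Let $C=\{(x,y)\in\BR^4\times\BR^4:x\ne y\}/t$ and $\varphi_0(x,y)=(x-y)/|x-y|$. A \emph{Gauss map} is a continuous $\varphi:C\to S^3$ such that $\varphi-\varphi_0$ tends to $0$ at infinity in $(\BR^4\times\BR^4)/t$. There is no condition near the diagonal.
\end{definition}

The formula $\varphi_s(x,y)=\varphi(x,x+(y-x)/s)$ contracts the space of Gauss maps to $\varphi_0$ as $s\to0$. So each $f$ gives a path of Gauss maps from $\varphi_0$ to $\varphi_0\circ(f\times f)$, unique up to homotopy. We regard it as a map $\varphi:[0,1]\times C\to S^3$. It is also a fiberwise Gauss map for the mapping torus of $f$, and any two of those are homotopic.

Let $\gamma$ be $\varphi$ followed by the degree one map that collapses the complement of a small cap about $e$ to the basepoint. Put $\Delta_k=\{(x,t^kx)\}\simeq S^1\times\BR^3$. For $k>0$ both ends of the path are equal to $-e$ on $\Delta_k$.

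\begin{definition}
The restriction $\psi_k$ of $\gamma$ to $(0,1)\times\Delta_k$ has compact support. Its stable class lies in $\pi_2^s(S^1_+)=\pi_2^s\oplus\pi_1^s$. Let $\eta_k(f)\in\BZ/2$ be the second component, that is, the class in $\pi_4S^3$ of the restriction to $x\in\{0\}\times\BR^3$.
\end{definition}

Similar chord invariants of pseudo-isotopies appear in \cite{Go}.

Choose a complex $J\supset S^3$ with a $7$-connected map to $K(\BZ,3)$, and with reduced mod $2$ cohomology only in degrees $3,5,6$. A stage of a homology decomposition of $K(\BZ,3)$ will do. The compactly supported cohomology of $(0,1)\times\Delta_j$ lies in degrees $4$ and $5$. So $\psi_j$ has a compactly supported null homotopy in $J$, unique up to homotopy.

To \emph{trivialize} $\gamma$ along $\Delta_j$ is to make it constant on small normal discs, and then to insert this null homotopy radially. The result $\omega$ takes values in $J$ and equals the basepoint near $\Delta_j$. Put
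$$\Omega_k(x,y)=\omega(x,y)\wedge\omega(y,t^kx).$$
The vectors $x-y$ and $y-t^kx$ add up to $-ke$, as do $f(x)-f(y)$ and $f(y)-f(t^kx)$. Hence $\Omega_k$ is the basepoint near infinity and near $s=0,1$.

\begin{definition}
Let $0<m<n$ and $k=m+n$. Trivialize along $\Delta_m$ and $\Delta_k$. Then $\Omega_k$ has compact support in the complement of $\Delta_0\cup\Delta_m\cup\Delta_k$. With $\iota$ the generator of $H^3$, define
$$\tau_{m,n}(f)=\int\Omega_k^*(\iota\times\iota)\cup\varphi(x,t^{-m}y)^*\iota\ \in\BZ .$$
\end{definition}

This is a topological form of the equivariant triple intersection of \cite{Le}, \cite{Wa}. The next invariant refines it in the way that Browder's quadratic form \cite{Br} refines a cup product.

Let $L$ be the fiber of $Sq^4:H\BZ/2\to\Sigma^4H\BZ/2$. Its homotopy groups are $\pi_0=\pi_3=\BZ/2$, and the unit induces the mod $2$ Hopf invariant $\pi_3^s\to\pi_3L$. Since $Sq^4\iota=0$, we have:
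\begin{equation}\label{unstable}
\text{the unit class in $L^3(S^3)$ extends over $K(\BZ,3)$.}
\end{equation}

\begin{construction}
Fix $k\ge1$. Trivialize along $\Delta_k$, and along $\Delta_{k/2}$ if $k$ is even. Let $O\subset(0,1)\times C$ be the complement of these diagonals. The involution $\sigma(x,y)=(y,t^kx)$ acts freely on $O$, and $\Omega_k$ is a compactly supported equivariant map from $O$ to
$$Q=(J\wedge S^3)\cup(S^3\wedge J)\cup\mathrm{diag}(J)\subset J\wedge J.$$
Write $x=p+\delta$ and $y=p-\delta+ke/2$, so that $\sigma(p,\delta)=(p+ke/2,-\delta)$. Define a unit quaternion by $\lambda=\delta/|\delta|$ for even $k$, and $\lambda=\exp(2\pi i\langle p,e\rangle)$ for odd $k$. Then $\lambda\sigma=-\lambda$. Frame $O/\sigma$ by the standard frame in $s$ and $p$, and $\lambda$ times the standard frame in $\delta$.

The pair $(\Omega_k,\lambda)$ maps $O/\sigma$ to
$$Q'=(Q\wedge_{\BZ/2}S^3_+)\cup D_2S^3,\qquad D_2S^3=(S^3\wedge S^3)\wedge_{\BZ/2}S^\infty_+=\Sigma^3\RP_3^\infty .$$
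Let $u\in H^6(Q';\BZ/2)$ be the external square of $\iota$. The quotient $Q'/D_2S^3$ is the wedge of $(J/S^3)\wedge S^3\wedge S^3_+$ and $(J/S^3)\wedge\RP^3_+$, so it has no mod $2$ cohomology in degree $10$. Also $Sq^4u=0$ on $\Sigma^3\RP_3^\infty$. Hence $Sq^4u=0$, and we fix a lift of $u$ to $L^6(Q')$.

Pull this lift back to $O/\sigma$ and evaluate it on the framed fundamental class. The result is $\nu_k(f)\in\pi_3L=\BZ/2$.
\end{construction}

\begin{lemma}\label{additive}
$\eta_k$, $\tau_{m,n}$ and $\nu_k$ are homomorphisms on $\mG$.
\end{lemma}

\begin{proof}
The choices are unique up to homotopy and can be made continuously along an isotopy. A path for a composite is the path for $f$, followed by the pullback under $f\times f$ of the path for $g$. Translate $f$ so that it is the identity near the compact supports of the classes of $g$. Then the pullback does not change those classes.
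\end{proof}

\section{The Invariants of a Barbell}\label{values}

\begin{theorem}\label{table}
Let $0\le m\le n$ and $n\ge1$. Then

i) $\eta_k(\Theta_{m,n})=0$ for all $k$;

ii) $\tau_{m',n'}(\Theta_{m,n})$ is $\pm1$ if $(m',n')=(m,n)$, and $0$ otherwise;

iii) $\nu_k(\Theta_{m,n})=1$ if and only if $(m,n)$ is $(0,k)$ or $(k/2,k/2)$.
\end{theorem}

\noindent\emph{Idea of Proof:} We cut and paste as in \cite{KuT}. A suitable Gauss map for the mapping torus differs from a product only where one point lies in the support of the barbell. There the invariants reduce to triple cup products.
\vskip 6pt

Take a barbell with empty word, and attach to its bar a loop $z$ with word $[x_m,y_{m+n}]$. A regular neighborhood $A\simeq S^1\vee S^2\vee S^2$ of the union lifts to disjoint copies $A_j=t^jA_0$ in $\BR^4$. Let $Y$ be the exterior of their union. Let $f$ be the barbell map whose bar makes the detour $z$, composed with the inverse of the one without the detour. It is supported in $A$, and it represents $\Theta_{m,n}$ by Proposition \ref{relations}.

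Let $E_A$ be the mapping torus of $f|A$, and let $Z=E_A\cup_\partial(S^1\times A)$. Let $Z_0$ be the union of $S^1\times A$ and one fiber of $E_A$. We regard maps defined on $A$ as maps on $Z_0$. The standard stable framing of $A$ extends over $Z$. Indeed, the derivative of a barbell map is null homotopic rel boundary, because $\pi_2SO=\pi_4SO=0$.

\begin{lemma}\label{Z}
The projections $a_1:A\to S^1$ and $a_2,a_3:A\to S^2$ extend over $Z$, and $\int_Za_1a_2a_3=\pm1$. Every map from $A$ to a topological group extends over $Z$.
\end{lemma}

\begin{proof}
The map $a_1$ extends because $H^1(A,\partial A)=0$. The map $a_2$ is dual to the cocore disc of $P_1$. A barbell map tubes this disc to a parallel copy of $P_2$ \cite[\S5]{BG}. For $f$ the two copies cancel in framed cobordism rel boundary. So $a_2$ extends, and likewise $a_3$.

With coefficients in $\BZ[z]/(z-1)^2$, twisted by $a_1$, the map $f$ changes the cocore by $\pm(z-1)[P_2]$. The Bockstein for these coefficients is the cup product with $a_1$. So $a_1a_2$ is Poincar\'e dual to $\pm P_2$, and $a_3[P_2]=1$.

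Finally, a map from $A$ to a group is homotopic to the product of a constant and three maps that factor through the $a_i$.
\end{proof}

\begin{lemma}\label{normal}
The mapping torus of $f$ has a fiberwise Gauss map $\varphi$ such that:

i) it is independent of time on $Y\times Y$;

ii) it is constant on $A_0\times A_j$ for $j\ne0$, and equals $-e$ there and on $\Delta_j$ for $j>0$;

iii) if one point lies in $A_0$ and the other is far away, it depends only on the latter.
\end{lemma}

\begin{proof}
For $j\neq0$ the linking numbers of $A_0$ with $A_j$ vanish, and their spheres are split. So $\varphi_0$ is null homotopic on $A_0\times A_j$. This holds rel $\Delta_j$, since $\Delta_j$ meets $A_0\times A_j$ in a retract and $S^3$ is a group. Thus we can arrange ii) and iii) on one fiber, by a homotopy that is small near infinity.

For $x\in A_0$ and $y\notin A_0$, divide $\varphi(x,y)$ by its value at a fixed $x$. This gives a map from $A$ to the group of maps $\BR^4\sm A_0\to S^3$ that are trivial on the other $A_j$ and far away. It extends over $E_A$ by Lemma \ref{Z}. Do the same with $x$ and $y$ exchanged.

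It remains to treat $A_0\times A_0$. The maps $\BR^4\sm\{y\}\to S^3$ with prescribed values outside a ball form a contractible space. So the map already defined for $y\in\partial E_A$, and on one fiber, extends to a map $\varphi'$ defined for all $y\in E_A$ and $x\ne y$. For $x\notin A_0$ it differs from the previous extension by a map $u$ from $\BR^4\sm A_0$ to a group, and $u$ is trivial far away.

In $\BR^4\sm A_0$ the loop of $A_j$ is a commutator, and each sphere of $A_j$ is a sum of oppositely oriented pairs of meridians of $z$. In a group, $\pi_1$ is abelian and acts trivially on $\pi_2$. So $u|A_j$ is null homotopic. Deform $\varphi'$ near the finitely many $A_j$ concerned, so that $u$ is trivial on them, and use $\varphi'$ for $y\in E_A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{table}]
The invariants can be computed on the mapping torus. For $\nu_k$ this uses that the framing of $O/\sigma$ extends over it. It does, because the framing is defined wherever $\lambda$ is, and that space deformation retracts to a subset on which $f\times f=\id$.

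Use the Gauss map of Lemma \ref{normal}. Then $\psi_k$ is constant, which proves i), and no trivialization is needed. The map $\Omega_k$ is the basepoint on every $A_0\times A_j$, since $j>0$ or $j<k$. Subtract the invariants of the product bundle, which vanish. What is left are integrals over $Z\times Y$ and $Y\times Z$, and $\sigma$ exchanges these two regions.

\step{Step 1: Cup products.} Classes of degree at most $2$ on $Z$ are determined by their restrictions to $Z_0$. Hence on $Z\times Y$ a Gauss map between $t^rx$ and $y$ has cohomology class
$$1\times b_0^r+a_1\times b_1^r+a_2\times b_2^r+a_3\times b_3^r .$$
Here $b^r_1,b^r_2,b^r_3$ are, up to sign, Alexander dual to the loop and the two spheres of $A_r$. They are classes relative to the other $A_j$ and to infinity. Suppose that $r_1,r_2,r_3$ are not all equal. We claim that
\begin{equation}\label{triple}
\int_Yb_1^{r_1}b_2^{r_2}b_3^{r_3}=\begin{cases}\pm1&\text{if }(r_2-r_1,r_3-r_1)=(m,m+n),\\0&\text{otherwise.}\end{cases}
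\end{equation}
Changing the relative lift of $b_1^{r_1}$ changes the integral by triple cup products of degree one classes on the $\partial A_j$. These vanish, since $\partial A_j=\#^3S^1\times S^2$. So we may take $b_1^{r_1}$ dual to the genus one surface bounded by the commutator $t^{r_1}z$. The integral is then the cup product of $b_2^{r_2}$ and $b_3^{r_3}$ on that surface, which gives \eqref{triple}.

For $\tau_{m',n'}$ put $k=m'+n'$. By Lemma \ref{Z}, the region $Z\times Y$ contributes the integrals \eqref{triple} for the permutations of $(0,m',k)$. The region $Y\times Z$ contributes those for $(0,-m',-k)$. The latter vanish, as $m\le n$ and $m'<n'$. This proves ii).

\step{Step 2: The framing.} Delete the sets $A_0\times A_j$. On what remains use a framing that is independent of time on $Y\times Y$. On $Z\times Y$ take the product framing, twisted by an extension of $\lambda$ given by Lemma \ref{Z}. The deleted sets, like the diagonals, have spines of codimension $4$. So the global extension of the framing can be chosen to agree with this one over the $3$-skeleton, which is all that affects $\nu_k$.

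The double cover is trivial over $Z\times Y$. So $\nu_k(f)$ is the Hopf invariant of the framed $3$-manifold in $Z\times Y$ dual to $\xi\wedge\zeta$, where $\xi=\gamma(x,y)$ and $\zeta=\gamma(y,t^kx)$. Let $H(\xi,\zeta)$ be this Hopf invariant for the product framing. Twisting by $\lambda$ changes it by the degree of $\lambda$, so
$$\nu_k(f)=H(\xi,\zeta)+\int_{Z\times Y}\xi\,\zeta\,\lambda .$$
For odd $k$ the integral is zero. For even $k$ it is odd exactly when $(m,n)=(k/2,k/2)$, by \eqref{triple}.

\step{Step 3: The Hopf invariant.} By \eqref{unstable}, applied to one variable at a time, $H(\xi,\zeta)$ depends only on the relative cohomology classes of $\xi$ and $\zeta$. Hence we may replace $\xi$ by the quaternion product of maps $\xi_i=a_i\wedge b_i^0$, $0\le i\le3$, where $a_0=1$. Here the $b_i^0$ are realized by maps to spheres, which is possible for dimension reasons. Replace $\zeta$ likewise.

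The Hopf construction on quaternion multiplication has Hopf invariant one. Therefore
$$H(\xi\xi',\zeta)=H(\xi,\zeta)+H(\xi',\zeta)+\int\xi\,\xi'\zeta,$$
and similarly in $\zeta$. So $H(\xi,\zeta)$ is the sum of the $H(\xi_i,\zeta_j)$ and of the integrals \eqref{triple} over the nonconstant triples in $\{0,k\}^3$. The second sum is odd exactly when $(m,n)=(0,k)$.

It remains to see that $\sum H(\xi_i,\zeta_j)=0$. Each term is the Hopf invariant of a product of framed manifolds in $Z$ and in $Y$. The terms with $i=j$ are empty, and a product of two factors of positive dimension has Hopf invariant zero. This leaves the pairs $(0,j)$ and $(j,0)$ with $j=2,3$. For each $j$ they give copies of $a_j^{-1}(\mathrm{pt})$, and the number of copies is the value of $\xi\zeta$ on $P_{j-1}\times Y$ in one fiber. That value is zero, because on a fiber $\Omega_k$ defines a class in $H^6_c((\BR^4\times\BR^4)/t)=0$.
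\end{proof}

\section{Polygons and Elements of Order Four}\label{polygons}

We first compute the chord invariants of the homeomorphism of Construction \ref{h}.

\begin{proposition}\label{eta}
$\eta_1(h)=1$ and $\eta_2(h)=0$.
\end{proposition}

\begin{proof}
By definition $\eta_2(h)$ is $\eta_1$ of the lift of $h$ to the double cover. That lift is the value of a configuration with two summands, in which each finger joins different summands. It lies in $\mB$ by Proposition \ref{germs}. So $\eta_2(h)=0$ by Theorem \ref{table}.

\step{Step 1: A loop of maps.} Let $X=M\#(S^2\times S^2)$, with standard spheres $R,G$. Move $R$ by the finger move and the twisted Whitney move. Homotopic spheres with a common framed dual are isotopic fixing that dual, when $\pi_1$ has no $2$-torsion \cite{Ga1}. Use this, with Convention \ref{conv}, first to return $R$ to its place fixing $G$, and then to return the image of $G$ fixing $R$. We get an isotopy $g_s$ of $X$ from $\id$ to $f\#\id$, where $f$ represents $h$. We may assume that $f$ is supported in a convex tube away from the summand.

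Let $a_s$ be the loop of maps of $\tilde X$ given by $g_s^{-1}$, followed by the straight line homotopy from $f^{-1}$ to $\id$. Let $\pi:\tilde X\to\BR\times B^3$ collapse the summands, which we keep off the slices $\{j\}\times B^3$, $j\in\BZ$. For large $l$ let
$$\Pi=\{(x,y):\ x\in\{0\}\times B^3,\ \pi(y)=x+re,\ 1\le r\le l\}\subset\tilde X\times\tilde X .$$
This is a stably framed $4$-manifold that misses the diagonal. Let $\Upsilon$ be the Thom class of the diagonal in stable cohomotopy. Then
$$\eta_1(h)=\int_{S^1\times\Pi}(a\times a)^*\Upsilon\ \in\pi_1^s .$$
Indeed, the isotopy contributes nothing. The straight line homotopy contributes the class of the direction of $f^{-1}(x)-f^{-1}(x+re)$, as a map of $(x,r)$ to $S^3$. That class is $\eta_1(f^{-1})$.

\step{Step 2: Replacing the diagonal.} The boundary of $S^1\times\Pi$ maps into the union $N$ of three sets: $\Delta_1=\{(x,tx)\}$, the pairs of distinct points with $x\in\partial\tilde X$, and the pairs with $y$ several slices ahead of $x$. Relative to the last two sets, the homology of $\tilde X\times\tilde X$ is free on products of $2$-spheres. Hence $H_*(\tilde X\times\tilde X,N)$ is free and vanishes above degree $4$, and in degree $4$ it is generated by such products and by $\Pi$. A stable cohomotopy class of degree $4$ is determined by its values on these.

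Let $a_R,a_G:\tilde X\to S^2$ be dual to intersecting lifts of $R,G$. Comparing values, we have relative to $N$
$$\Upsilon=\sum_jt^j(a_R\times a_G+a_G\times a_R).$$
Put $\rho=a^*a_R$ and $\kappa=a^*a_G$. These are compactly supported classes on $S^1\times\tilde X$, and $\rho$ and $t^i\kappa$ have disjoint supports for $i\ne0$.

\step{Step 3: The integral.} Let $\epsilon$ be the nonzero reduced class in $\pi^0_s(S^1)$. Stably we can deform $\rho$ and $\kappa$ to
$$\rho'=a_R+\epsilon\sum_it^i(p_ia_R+q_ia_G),\qquad\kappa'=a_G+\epsilon\sum_it^i(p_i'a_G+q_i'a_R),$$
plus terms of higher filtration, which can be supported away from the spheres, the slices and each other. These representatives vanish on the slices, so they contribute nothing to the integral over $\Pi$. Thus the contribution of $\sum t^j(\rho\times\kappa)$ comes entirely from the deformation, along the face $r=1$.

During the deformation the product $\rho\cdot t^{-1}\kappa$ traces out a compact framed surface. The contribution is the sum of its intersections with all the slices. Its boundary is dual to $\rho'\cdot t^{-1}\kappa'$. This has class $p_{-1}\in\pi_1^s$ in one summand, $p_1'$ in the next, and $0$ in the others. So $p_1'=p_{-1}$, the slice between these two summands contributes $p_{-1}$, and the other slices contribute $0$. In the same way $\sum t^j(\kappa\times\rho)$ contributes $p_1$. Therefore $\eta_1(h)=p_1+p_{-1}$.

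For $i\neq0$, $p_i$ is the Hopf invariant of $\rho$ on $S^1\times t^iG$. It counts the circles in which the track of $R$ meets $S^1\times t^iG$, framed by the normal bundle of $R$. There is just one such circle, with $i=\pm1$, made by the finger move and the Whitney move. Its framing would be zero for the untwisted Whitney disc. The twist about the arc in $R$ changes it by one. So $\eta_1(h)=1$.
\end{proof}

The next construction is an analogue of the Fuller trace for periodic points; see \cite{MP}.

\begin{construction}
Fix $k,n\ge1$. Let $\mP=(\BR^4)^n/t$ be the space of polygons $(x_1,\dots,x_n)$, and put $x_{n+1}=t^kx_1$. The cyclic group $C_n$ acts by shifting the vertices. The space $\mP$ is equivariantly parallelized, and it retracts to a circle on which the generator acts by $k/n$ of a turn.

Given a Gauss map, let $v(x,y)=|x-y|\varphi(x,y)$ and $v(x,x)=0$. The map
$$D=\big(v(x_1,x_2),\dots,v(x_n,x_{n+1})\big):\mP\to(\BR^4)^n\sm0$$
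is equivariant. Consider the polygons all of whose nondegenerate sides have $\varphi=e$. They form a compact set, because $\varphi$ is close to $\varphi_0$ near infinity and the sides add up to $-ke$. At the two ends of the path for $f$ there are none. So the preimage of the ray through $(e,\dots,e)$ defines a compactly supported equivariant stable cohomotopy class on $(0,1)\times\mP$. Its dual is
$$\Lambda_{k,n}(f)\in\pi_2^{C_n}(S^1_+).$$
This is a homomorphism, as in Lemma \ref{additive}.
\end{construction}

Let $S/2=S^2\cup_2e^3$. For an equivariant stable map $S/2\to S^1_+$, forget the action and compose with $S^1_+\to S^0\to L$. Call the resulting element of $L^0(S/2)=\BZ/2$ its \emph{Hopf class}.

\begin{lemma}\label{lambda}
i) The underlying class of $\Lambda_{k,n}(f)$ is $\psi_k(f)$. For even $n$, the geometric $C_2$-fixed points of $\Lambda_{2,n}(f)$ have underlying class $\psi_1(f)$.

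ii) $\Lambda_{k,n}(V_jf)=0$ unless $j$ divides $k$. In that case it is the image of $\Lambda_{k/j,n}(f)$ under a $j$-fold covering of circles.

iii) If $2f=0$, then $\Lambda_{k,n}(f)$ has an extension over $S/2$ with zero Hopf class.
\end{lemma}

\begin{proof}
i) Forget the action, and move the ray through $(ce,\dots,ce,e)$ from $c=1$ to $c=0$. At $c=0$ the first $n-1$ coordinates of $D$ give a Thom class of the diagonal $x_1=\dots=x_n$, and the last gives $\psi_k$. For $k=2$, the $C_2$-fixed polygons are the polygons with $k=1$ and $n/2$ vertices.

ii) The construction makes sense for the screw motion $t_a$ in place of $t$, if we rotate the $i$-th coordinate of $D$ back through the angle $2\pi a\langle x_i,e\rangle$. It varies continuously with $a$, so we may take $a=1/j$. Then $V_jf$ lifts to $j$ rescaled copies of $f$ in parallel tubes, which we may take far apart. The polygons that contribute have bounded diameter and lie near one tube. Such a polygon closes up only if $t_a^k$ preserves the tube, that is, if $j$ divides $k$. Near the tube we recover the construction for $f$ and $k/j$.

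iii) The mapping torus of $f$ extends to a bundle $E\to\RP^2$. Extend the Gauss map fiberwise, and replace $|x-y|$ by a fiberwise length made with a partition of unity. We obtain an equivariant class on the bundle of polygons. Straight line homotopies give a proper equivariant fiber homotopy equivalence of this bundle with $\RP^2\times\mP$. So the class is an extension of $\Lambda_{k,n}(f)$ over $\Sigma\RP^2=S/2$.

As in i), the underlying class is the product of a Thom class with the compactly supported map $\psi_k:E\to S^3$. This map is zero in $H^3_c(E;\BZ)$, which injects into $H^3_c$ of a fiber. By \eqref{unstable} it is zero in $L^3_c(E)$. So the Hopf class vanishes.
\end{proof}

\begin{theorem}\label{four}
Let $f\in\mG$ satisfy $\eta_1(f)\ne\eta_2(f)$. Then $2\sum_{j\in I}V_jf\ne0$ for every finite nonempty set $I$ of positive integers.
\end{theorem}

\begin{proof}
Let $j=\min I$ and $n=4j$. We use the tom Dieck splitting \cite[V.11]{LMS}. An equivariant stable map to $S^1_+$, from a complex with trivial action, is the same as a collection of stable maps to the spaces $(Y_H)_+$. Here $H\subset C_n$ runs over the subgroups that act trivially on $S^1$, and $Y_H$ is the homotopy quotient of $S^1$ by $C_n/H$. The underlying map is the sum of their composites with the transfers of the coverings $S^1\to Y_H$. For the geometric $H$-fixed points, only the subgroups containing $H$ occur in this sum.

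Let $\chi_H\in L^0(Y_H)$ be the transfer followed by $S^1_+\to L$. Below, all these coverings have even degree, so $\chi_H\in H^3(Y_H;\BZ/2)$. The Hopf class is the sum of the pullbacks of the $\chi_H$.

\step{Case $k=2j$.} The generator acts by a half turn, and $Y_H\simeq S^1\times BC_m$ for some $m$. Over $BC_m$ the covering consists of two isomorphic parts, so $\chi_H$ vanishes there. As $H_3(BC_m;\BZ)\to H_3(Y_H;\BZ)$ is onto, $\chi_H$ vanishes on $\pi_3^s$. Hence all extensions of a given class over $S/2$ have the same Hopf class.

\step{Case $k=1$.} The action is free and the only $Y_H$ is a circle. So $\Lambda_{1,n}(f)$ has order at most two, and extends with zero Hopf class.

\step{Case $k=2$.} Here $Y_{C_2}$ is a circle, and for the trivial subgroup we get $Y\simeq S^1\times\RP^\infty$. Let $s,w$ be the degree one classes of the two factors. The covering $S^1\to Y$ is a composite. First take the covering of even degree $n/2$ of the circle factor, with class $s'$ upstairs. Then take the double covering classified by $s'+w$.

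The class $\chi$ of a double covering is the cube of its characteristic class, since the double cover of the framed manifold $SO(3)$ is $S^3$ with its Lie framing. So for $Y$,
$$\chi=\mathrm{tr}\,(s'+w)^3=sw^2=Sq^1(sw).$$

Let $y\in\pi_2^s(Y_+)$ be the component of $\Lambda_{2,n}(f)$. By Lemma \ref{lambda} i), its transfer is $\psi_2(f)-\psi_1(f)$, whose $\pi_1^s$ component is nonzero. That component is the transfer of $y\cap s\in\pi_1^s(\RP^\infty_+)$ for the double covering. This transfer kills the summand $\pi_1^s$, so $y\cap s$ is nonzero in homology. Thus $\langle sw,y\rangle=1$.

The group containing $\Lambda_{2,n}(f)$ has exponent two, so the class extends over $S/2$. Since $Sq^1$ is nonzero on $H^2(S/2;\BZ/2)$, every extension has nonzero Hopf class.

\vskip 6pt
Now let $F=\sum_{i\in I}V_if$. The only elements of $I$ that can divide $2j$ are $j$ and $2j$. By Lemma \ref{lambda} ii), $\Lambda_{2j,n}(F)$ is the image of $\Lambda_{2,n}(f)$, plus possibly the image of $\Lambda_{1,n}(f)$. So it has an extension with nonzero Hopf class. By the first case it has none with zero Hopf class. By Lemma \ref{lambda} iii), $2F\ne0$.
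\end{proof}

\section{The Classification and an Application}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{relations}, $\mB$ is generated by the $\Theta_{m,n}$ with $0<m<n$, the $\Theta_{0,k}$ and the $\alpha_{2j}$. The last two families have order at most two. By Theorem \ref{table}, the $\tau_{m,n}$ and $\nu_k$ are dual, up to sign, to the first two families, and they vanish on the third.

Since $2h\in\mB$, only finitely many $\tau_{m,n}(h)$ are nonzero. Change $h$ by an element of $\mB$ so that they all vanish, and again put $h_k=V_kh$. Theorem \ref{generate} and Proposition \ref{eta} remain true. Now $2h\in\mB$ is killed by all $\tau_{m,n}$ and $\nu_k$, and it is nonzero by Theorem \ref{four}. So for some $d\ge1$ and $c_j\in\BZ/2$ with $c_d=1$,
\begin{equation}\label{double}
2h_k=\sum_{j=1}^dc_j\,\alpha_{2jk}\qquad\text{for all }k.
\end{equation}

The $\alpha_{2j}$ are independent over $\BZ/2$. For if $\sum_{i\in I}\alpha_{2i}=0$, then applying $\sum c_jV_j$ gives $2\sum_{i\in I}h_i=0$, so $I$ is empty by Theorem \ref{four}. Thus the three families form a basis of $\mB$.

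A nonempty sum of distinct $h_k$ has order four, so it does not lie in $\mB$. Hence the $h_k$ form a basis of the $\BZ/2$-vector space $\mG/\mB$. By \eqref{double}, the $2h_k$ together with the $\alpha_{2j}$, $d\nmid j$, form a basis for the span of the $\alpha_{2j}$. This gives the formula for $\mG$. Dividing by the $\alpha_k$ gives the formula for $S^1\times S^3$, by Proposition \ref{kernel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
The relations of \S\ref{barbell} hold smoothly modulo $\Diff(B^4\fix\partial)$, and the $\theta_k$ are smoothly trivial in $S^1\times S^3$ \cite[\S3]{BG}. We have just shown that there are no further relations, even topologically.
\end{proof}

Budney and Gabai \cite[\S11]{BG} conjectured that the barbells $\theta_k$ and $\alpha_k$ are nontrivial. More strongly, they conjectured that the isotopy extension map
$$p:\pi_1\Emb(S^1,S^1\times S^3;S^1\times\{*\})\to\pi_0\big(\Diff(M\fix\partial)/\Diff(B^4\fix\partial)\big)$$
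has the same kernel as their invariant $W_2$. The first statement is true and the second is not.

\begin{corollary}
The $\theta_k$, $k\ge2$, form a basis of a subgroup $(\BZ/2)^\infty$. The kernel of $p$ consists of the loops for which $W_2$ is divisible by two.
\end{corollary}

\begin{proof}
By \cite[\S2]{BG}, the loops defining the $\theta_k$ map under $W_2$ to a basis of its target. The kernel of $W_2$ is generated by the rotation of the circle, which $p$ kills. Now use $\theta_{k+1}-\theta_k=\alpha_k$ and Theorem \ref{smooth}.
\end{proof}

\section{Conjectures and Questions}\label{questions}

\begin{conjecture}
In Theorem \ref{main} we have $d=1$. Equivalently, $2h_k=\alpha_{2k}$ for all $k$.
\end{conjecture}

\begin{question}
Is $h_1$ isotopic to a diffeomorphism? By Theorem \ref{main} this holds if and only if every locally flat $3$-ball bounded by $U$ is isotopic, fixing $U$, to a smooth one.
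\end{question}

\begin{question}
Is there a smooth knotted $3$-ball in $S^4$ that is topologically standard?
\end{question}

\end{document}
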